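\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{{\bf Remark}}
\newtheorem{Example}{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\bary}{\mathop{\rm bar}\nolimits}
\newcommand{\Var}{\mathop{\rm Var}\nolimits}
\newcommand{\cor}{\mathop{\rm cor}\nolimits}
\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The fixed-point threshold for Hadamard manifolds]
{Energy of quadrilaterals and the fixed-point threshold of random groups
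for Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that at every density greater than $1/4$, a random group of Gromov's density
model fixes a point in each of its isometric actions on a Hadamard manifold, of finite or
infinite dimension. The value $1/4$ is sharp. The proof cuts each relator into four arcs
and plays the growth of $n$-step energy against the quadrilateral inequality of $\cat$
geometry. It also applies to $\cat$ spaces with mild singularities. As a consequence,
above density $1/4$ all finite-dimensional complex representations of a random group are
unitarizable, and all its homomorphisms to the groups $\mathrm{GL}(n,\Z)$ and to mapping
class groups have finite image.
\end{abstract}

\section*{Introduction}

In Gromov's density model \cite{Gromov1}, a random group is presented by $m\geq 2$
generators and $(2m-1)^{d\ell}$ relators of length $\ell$ chosen at random. The number $d$
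is the density, and one asks what holds with probability tending to one as
$\ell\to\infty$. For $d<1/2$ the group is infinite and hyperbolic; see \cite{Ollivier}.
Given a family $\mathcal Y$ of metric spaces, a group is said to have property
F$\mathcal Y$ if each of its isometric actions on a member of $\mathcal Y$ has a global
fixed point. A basic problem is to find the density at which a random group acquires
this property.

For Hilbert spaces, where F$\mathcal Y$ is Kazhdan's property (T), the problem has just
been solved. \.Zuk \cite{Zuk} and Kotowski and Kotowski \cite{KK} obtained property (T)
above density $1/3$, and Ashcroft \cite{Ashcroft} showed that it fails below $1/4$.
Oppenheim \cite{Oppenheim} closed the gap, proving that above $1/4$ a random group has
property (T), and indeed fixed points in $L^p$-spaces.

For curved spaces the gap has remained. The spectral criteria of Wang \cite{Wang} and of
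Izeki and Nayatani \cite{IN} give fixed points in Hadamard manifolds, and they were applied
to random groups in \cite{IKN1}. They require triangular relations, however, and stop at
density $1/3$, below which a typical word of length $\ell/3$ occurs in no relator.
Izeki \cite{Izeki} obtained fixed points in $\cat$ spaces for a model with unreduced
relators at suitably chosen densities. Kozma and Lubotzky \cite{KL} ruled out, at every
positive density, linear representations with large image whose degree is fixed in advance.
As far as we know, for $1/4<d<1/3$ it was open even whether a random group can be a discrete
subgroup of some $\mathrm{SL}(n,\R)$.

In this paper we determine the threshold for Hadamard manifolds. We prove that at every
density $d>1/4$, a random group has fixed-point property for all Hadamard manifolds
simultaneously, with no restriction on dimension or curvature
(Theorem \ref{main}). Hilbert spaces are included, so by Ashcroft's theorem the threshold
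is exactly $1/4$. In fact a constant multiple of $\ell^5(2m-1)^{\ell/4}$ relators suffices.
For fixed $d>1/4$ the theorem also covers the $\cat$ spaces whose Izeki--Nayatani invariant
$\delta$ is at most a constant times $(d-1/4)^4$, and those whose spaces of directions have
covering numbers at most exponential in $\ell$, with a small exponent. It follows that above
density $1/4$ a random group has no infinite image in any $\mathrm{GL}(n,\Z)$ or in any
mapping class group. By contrast, below density $1/6$ it embeds in some $\mathrm{GL}(n,\Z)$
\cite{OW, Agol, HW}.

Our starting point is Gromov's $n$-step energy \cite{Gromov2}, as developed by Izeki, Kondo
and Nayatani \cite{IKN2} for the graph model. The $n$-step energy of a harmonic equivariant
map into a $\cat$ space grows at least linearly in $n$, so relations which prevent this growth
force a fixed point. In \cite{IKN2} the growth is prevented by the spectral gap of a single
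expander. Here we cut each relator into four arcs of length about $\ell/4$, making one arc a
little longer than the arc opposite to it. Above density $1/4$, adjacent arcs are nearly
independent. The two corners at the ends of the long side are therefore, on average, no more
acute than right angles. In nonpositive curvature the opposite side then cannot be shorter,
which contradicts the growth of energy. This argument does not use \cite{Oppenheim}, whose
criterion is based on a quadratic form and harmonicity, and it gives another proof of property
(T) above $1/4$. Relations of length four were also exploited, in the square model and for
Banach targets, by Orlef and Odrzyg\'o\'zd\'z \cite{OO}. We reach the fixed point by taking
barycenters repeatedly, as Naor and Silberman do in \cite{NS}.

The plan is the following. Section 1 collects facts about $\cat$ spaces. In Section 2 we prove
the two energy inequalities, one for growth and one for quadrilaterals; the second involves a
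quantity which we call the Pythagorean defect. In Section 3 we prove a fixed-point theorem for
random groups in terms of this defect. In Section 4 we estimate the defect and deduce the
results stated above. The probabilistic input is proved in the Appendix.

\section{Preliminaries on $\cat$ spaces}

All $\cat$ spaces are assumed complete. Our general references are \cite{BH} and \cite{Sturm}.
If $c\colon[0,1]\to Y$ is a geodesic in a $\cat$ space $Y$ and $p\in Y$, then
\begin{equation}\label{cat}
d_Y(p,c(u))^2\leq (1-u)\,d_Y(p,c(0))^2+u\,d_Y(p,c(1))^2-u(1-u)\,d_Y(c(0),c(1))^2 .
\end{equation}
The following consequence is standard.

\begin{Lemma}\label{quad}
For any $p_1,p_2,p_3,p_4\in Y$, with $p_5=p_1$,
$$
d_Y(p_1,p_3)^2+d_Y(p_2,p_4)^2\leq \sum_{i=1}^4 d_Y(p_i,p_{i+1})^2 .
$$
\end{Lemma}

\begin{proof}
Let $p$ be the midpoint of $p_2$ and $p_4$. We have
$d_Y(p_1,p_3)^2\leq 2d_Y(p_1,p)^2+2d_Y(p_3,p)^2$. Apply \eqref{cat} to both terms.
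\end{proof}

Except in the Appendix, random variables are defined on finite probability spaces. For a random
point $V$ of $Y$, the function $p\mapsto \Ex\, d_Y(V,p)^2$ has a unique minimizer, the
{\it barycenter} $\bary V$. We denote the minimum value by $\Var V$. The {\it variance
inequality} (see \cite{Sturm} or \cite[\S 2.2]{IKN2}) states that
\begin{equation}\label{variance}
\Ex\, d_Y(V,p)^2\geq \Var V+d_Y(\bary V,p)^2\qquad (p\in Y).
\end{equation}

For $o\in Y$, let $S_oY$ be the space of directions and $TC_oY$ the tangent cone at $o$.
For $u,v\in TC_oY$ put $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. The natural map
$\pi_o\colon Y\to TC_oY$ satisfies $|\pi_o(p)|=d_Y(o,p)$ and does not increase distances. Thus
\begin{equation}\label{cosine}
d_Y(p,p')^2\geq d_Y(o,p)^2+d_Y(o,p')^2-2\langle \pi_o(p),\pi_o(p')\rangle .
\end{equation}

\begin{Lemma}\label{firstvar}
If $o=\bary V$, then $\Ex\langle\pi_o(p),\pi_o(V)\rangle\leq 0$ for every $p\in Y$.
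\end{Lemma}

\begin{proof}
Let $c\colon[0,1]\to Y$ be the geodesic from $o$ to $p$. By the first variation formula
\cite[II.3.6]{BH}, the right derivative of $\Ex\,d_Y(V,c(u))^2$ at $u=0$ equals
$-2\Ex\langle\pi_o(p),\pi_o(V)\rangle$. It is nonnegative because $o$ is a minimizer.
\end{proof}

\begin{Definition}
The {\it maximal correlation} $\cor(\xi,\zeta)$ of two random variables is the least
$\lambda\geq0$ such that
\begin{equation}\label{cor}
\Ex\langle \varphi(\xi)-\Ex\varphi(\xi),\,\psi(\zeta)-\Ex\psi(\zeta)\rangle
\leq \lambda\sqrt{\Var\varphi(\xi)}\sqrt{\Var\psi(\zeta)}
\end{equation}
for all real-valued functions $\varphi$ and $\psi$.
\end{Definition}

Summing over coordinates and using the Cauchy--Schwarz inequality, we see that \eqref{cor} then
holds for functions with values in a Hilbert space. Replacing $\xi$ or $\zeta$ by a function of
it does not increase the maximal correlation.

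\section{The $n$-step energy and quadrilaterals}

Throughout this section a group $F$ acts isometrically on a $\cat$ space $Y$.

\subsection{Growth of energy}

For a finitely supported probability measure $\alpha$ on $F$ and $x,y\in Y$, put
$$
E_\alpha(x,y)=\sum_{w\in F}\alpha(w)\,d_Y(x,wy)^2 .
$$
For a random walk $\mu$, the number $\frac12E_{\mu^n}(x,x)$ is the $n$-step energy of the
equivariant map $w\mapsto wx$ in the sense of \cite{IKN2}. We allow two base points because our
measures will not be symmetric.

\begin{Proposition}\label{growth}
Let $x\in Y$, let $w$ have law $\alpha$, and put $y=\bary(w^{-1}x)$. Then for every finitely
supported probability measure $\beta$ on $F$ and every $z\in Y$,
$$
E_{\alpha*\beta}(x,z)\geq E_\alpha(x,y)+E_\beta(y,z).
$$
\end{Proposition}

\begin{proof}
For fixed $v\in F$, inequality \eqref{variance} gives
$$
\Ex\,d_Y(x,wvz)^2=\Ex\,d_Y(w^{-1}x,vz)^2\geq E_\alpha(x,y)+d_Y(y,vz)^2 .
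$$
Average over $v$ with respect to $\beta$.
\end{proof}

\begin{Remark}
If $\mu$ is symmetric and $w\mapsto wx$ is harmonic, then $y=x$ for $\alpha=\mu$, and we recover
the inequality $E_{\mu^n}\geq nE_\mu$ of \cite[\S 2.2]{IKN2}.
\end{Remark}

\subsection{Opposite sides of a quadrilateral}

\begin{Definition}
For $\lambda\geq 0$, the {\it Pythagorean defect} $\eps_Y(\lambda)$ is the least $\eps\geq0$
such that
\begin{equation}\label{pyth}
\Ex\,d_Y(U,V)^2\geq(1-\eps)\bigl(\Ex\,d_Y(U,\bary V)^2+\Var V\bigr)
\end{equation}
for all random points $U,V$ of $Y$ with $\cor(U,V)\leq\lambda$.
\end{Definition}

By \eqref{variance}, we have $\eps_Y(0)=0$ for every $\cat$ space. So the defect measures how
stable the variance inequality is when independence is weakened.

\begin{Proposition}\label{opposite}
Let $g_1,g_2,g_3,g_4$ be random elements of $F$ whose product $g_1g_2g_3g_4$ always acts
trivially on $Y$. Suppose that $\cor(g_1,g_2)\leq\lambda$ and $\cor(g_1,g_4)\leq\lambda$, and let
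$\eps\geq\eps_Y(\lambda)$. Given $x_0,y_0\in Y$, put
$$
z=\bary(g_2x_0),\qquad x=\bary(g_4^{-1}y_0).
$$
Then
$$
(1-2\eps)\,\Ex\,d_Y(x,g_1z)^2\leq \Ex\,d_Y(x_0,g_3y_0)^2
+\eps\bigl(\Var(g_2x_0)+\Var(g_4^{-1}y_0)\bigr).
$$
\end{Proposition}

\begin{proof}
Consider the random quadrilateral
$$
p_1=x,\quad p_2=g_1z,\quad p_3=g_1g_2x_0,\quad p_4=g_1g_2g_3y_0=g_4^{-1}y_0 .
$$
The mean squares $A_i=\Ex\,d_Y(p_i,p_{i+1})^2$ of its sides are
\begin{align*}
A_1&=\Ex\,d_Y(x,g_1z)^2, & A_2&=\Var(g_2x_0),\\
A_3&=\Ex\,d_Y(x_0,g_3y_0)^2, & A_4&=\Var(g_4^{-1}y_0).
\end{align*}
Apply \eqref{pyth} to $U=g_1^{-1}x$, $V=g_2x_0$, and then to $U=g_1z$, $V=g_4^{-1}y_0$. This gives
$$
\Ex\,d_Y(p_1,p_3)^2\geq(1-\eps)(A_1+A_2),\qquad
\Ex\,d_Y(p_2,p_4)^2\geq(1-\eps)(A_1+A_4).
$$
By Lemma \ref{quad}, we get $(1-\eps)(2A_1+A_2+A_4)\leq A_1+A_2+A_3+A_4$, which is the assertion.
\end{proof}

Note that no independence is required of $g_3$, and that the diagonals, whose distribution we
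will not be able to control, have disappeared from the conclusion.

\section{A fixed-point theorem for the density model}

\subsection{The model}

Let $m\geq2$, let $F$ be the free group on $s_1,\dots,s_m$, and put
$S=\{s_1^{\pm1},\dots,s_m^{\pm1}\}$ and $q=2m-1$. Let $\Gamma(m,\ell,N)$ be the quotient of $F$ by
$N$ relators, chosen independently and uniformly among the cyclically reduced words of length
$\ell$. The {\it random group at density} $d$ is $\Gamma(m,\ell,\lfloor q^{d\ell}\rfloor)$. It is
said to have a property if the probability that it does tends to one as $\ell\to\infty$.

Write $s=s_1$. Let $W_n$ be the set of reduced words of length $n$, so that $|W_n|=2mq^{n-1}$ for
$n\geq1$. Let $W_n^*$ be the set of those which begin and end with $s$, and let $\omega_n$ be the
uniform probability measure on $W_n^*$. Choosing the letters one at a time, we find
\begin{equation}\label{count}
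2q^{n-3}\leq|W_n^*|\leq q^{n-2}\qquad(n\geq3).
\end{equation}
Any concatenation of words from the sets $W_n^*$ is cyclically reduced. We denote by $F^+$ the
subgroup of index two in $F$ formed by the words of even length.

\subsection{Energy of reduced words}

Let $F$ act isometrically on $Y$, and put
$$
\sigma_n(y)=\Bigl(\frac1{|W_n|}\sum_{w\in W_n}d_Y(y,wy)^2\Bigr)^{1/2}.
$$
The prefixes and suffixes of a uniformly distributed reduced word are uniformly distributed. The
triangle inequality therefore gives
\begin{equation}\label{triangle}
\sigma_{i+j}(y)\leq\sigma_i(y)+\sigma_j(y),\qquad
\sigma_n(x)\leq\sigma_n(y)+2d_Y(x,y),
\end{equation}
while \eqref{count} gives
\begin{equation}\label{dominated}
E_{\omega_n}(y,y)\leq mq^2\sigma_n(y)^2\qquad(n\geq3).
\end{equation}
We need a converse to \eqref{dominated} whose constant does not depend on $n$.

\begin{Lemma}\label{comparison}
There is a constant $K_1=K_1(m)$ such that for all $n\geq8$, all even $j\leq n$ and all $x,y\in Y$,
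$$
\sigma_j(y)^2\leq K_1\min\{E_{\omega_n}(x,y),\,E_{\omega_n}(y,x)\}.
$$
\end{Lemma}

\begin{proof}
The number $E_{\omega_n}(y,x)$ is the average of $d_Y(x,wy)^2$ over the words $w\in W_n$ which
begin and end with $s^{-1}$. By symmetry between $s$ and $s^{-1}$, it suffices to bound
$\sigma_j(y)$ in terms of $v=E_{\omega_n}(x,y)^{1/2}$.

Let $1\leq h\leq n-2$. Let $u,u'$ be random words in $W_h$ ending with $s$, each of which takes any
given value with probability at most $Mq^{-h}$. We claim that
\begin{equation}\label{suffix}
\bigl(\Ex\,d_Y(uy,u'y)^2\bigr)^{1/2}\leq2\sqrt M\,v .
\end{equation}
Given $u$ and $u'$, choose $p$ uniformly among the words in $W_{n-h}$ which begin with $s$ and for
which $pu$ and $pu'$ are reduced. At most three letters are forbidden in the last position, so
there are at least $q^{n-h-2}$ choices. Hence $pu$ lies in $W_n^*$ and takes any given value with
probability at most $Mq^{2-n}\leq M/|W_n^*|$. The same holds for $pu'$. Now \eqref{suffix} follows
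from $d_Y(uy,u'y)\leq d_Y(x,puy)+d_Y(x,pu'y)$.

We first use \eqref{suffix} with $h=3$, $M=q^3$ and nonrandom words. It shows that the elements
$u^{-1}u'$, where $u,u'\in W_3$ end with $s$, move $y$ by at most $2q^{3/2}v$. These elements
generate $s^{-1}Hs$, where $H$ is generated by the elements $(ab)^{-1}(a'b')$ with
$ab,a'b'\in W_2$ and $b,b'\neq s^{-1}$. Taking $a=a'$ and $b=s$, we get $s^{-1}b'\in H$ for every
letter $b'\neq s^{-1}$. Taking $a=s$, $a'=s^{-1}$ and $b=b'=s_2$, we see that $H$ contains
$$
s_2^{-1}s^{-2}s_2=(s^{-1}s_2)^{-1}s^{-2}(s^{-1}s_2),
$$
and hence $s^{-2}$. So $H$ contains $s^{-1}b$ for all $b\in S$, and $s^{-1}Hs=H=F^+$. Consequently
$$
D:=\max_{w\in W_2}d_Y(y,wy)\leq Kv
$$
for a constant $K$ depending only on $m$.

Now let $j\geq2$ be even and let $w$ be uniform in $W_j$. Write $w=u_1^{-1}u_2$, where $u_1$ and
$u_2$ are each uniform in $W_{j/2}$. Choose $e_i\in W_2$, depending on $u_i$, so that $u_ie_i$ is
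reduced and ends with $s$. Then \eqref{suffix} applies to $u_1e_1$ and $u_2e_2$, with
$h=j/2+2\leq n-2$ and $M=q^2$. Since
$$
d_Y(y,wy)=d_Y(u_1y,u_2y)\leq d_Y(u_1e_1y,u_2e_2y)+2D,
$$
we obtain $\sigma_j(y)\leq(2q+2K)v$.
\end{proof}

\subsection{The theorem}

\begin{Theorem}\label{general}
For each $m\geq2$ there are constants $c_0>0$ and $K_0$ with the following property. Let
$\ell\geq64$, let $t$ be an even integer with $8\leq t\leq\ell/2$, and suppose that
$$
0<\eta\leq c_0(t/\ell)^2,\qquad N\geq K_0\,\ell\,\eta^{-2}q^{(\ell+3t)/4}.
$$
Then with probability at least $1-e^{-\ell}$, the group $\Gamma(m,\ell,N)$ has fixed-point property
for all $\cat$ spaces $Y$ with $\eps_Y(3\eta)\leq c_0(t/\ell)^2$.
\end{Theorem}

We cut the relators into arcs of lengths $k+t$, $b$, $k$ and $k$, where
$$
k=2\lfloor(\ell-t)/8\rfloor,\qquad b=\ell-3k-t .
$$
Thus $k$ is even, $8\leq k\leq b<k+8$, and $k+t\leq(\ell+3t)/4$. The only property of the relators
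which we use is the following one, proved in the Appendix.

\begin{Proposition}\label{random}
There is a constant $K_0=K_0(m)$ such that, if $0<\eta\leq1/2$ and
$N\geq K_0\ell\eta^{-2}q^{k+t}$, then with probability at least $1-e^{-\ell}$ the relators have the
following property. There exist random words $g_1,g_2,g_3,g_4$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $g_1g_2g_3g_4$ is always one of the relators,
\item the laws of $g_1,g_2,g_3,g_4$ lie between $1-\eta$ and $1+\eta$ times
$\omega_k*\omega_t$, $\omega_b$, $\omega_k$, $\omega_k$ respectively,
\item $\cor(g_1,g_2)\leq3\eta$ and $\cor(g_1,g_4)\leq3\eta$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{general}]
The constant $c_0\leq1$ will be chosen below. Fix relators for which the conclusion of
Proposition \ref{random} holds. Let the group act on a space $Y$ with
$\eps_Y(3\eta)\leq\eps:=c_0(t/\ell)^2$, and regard this as an action of $F$. We write $A\lesssim B$
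if $A\leq KB$ for a constant $K$ which depends only on $m$, and not on the choice of $c_0$.

Let $w$ have law $\omega_k$, and put
$$
\Phi(y)=\Var(wy)=\min_{x\in Y}E_{\omega_k}(x,y).
$$
By Lemma \ref{comparison} and \eqref{dominated},
\begin{equation}\label{control}
\sigma_j(y)^2\lesssim\Phi(y)\quad(j\leq k\ \text{even}),\qquad
E_{\omega_k}(y,y)\lesssim\Phi(y).
\end{equation}
Starting from any $y_0\in Y$, define successively
$$
x_0=\bary(wy_0),\quad z=\bary(g_2x_0),\quad x=\bary(g_4^{-1}y_0),\quad y_1=\bary(w^{-1}x).
$$
We will show that $y_1$ is close to $y_0$ and that $\Phi(y_1)$ is definitely smaller than
$\Phi(y_0)$.

\smallskip
{\it Step 1: distances and variances.}
By \eqref{variance}, (ii) and \eqref{control},
\begin{gather*}
d_Y(x_0,y_0)^2\leq E_{\omega_k}(y_0,y_0)\lesssim\Phi(y_0),\\
\Var(g_4^{-1}y_0)+d_Y(x,y_0)^2\leq 2E_{\omega_k}(y_0,y_0)\lesssim\Phi(y_0).
\end{gather*}
Using \eqref{dominated} and \eqref{triangle} as well, we get
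$$
d_Y(y_1,x)^2\leq E_{\omega_k}(x,x)\lesssim\bigl(\sigma_k(y_0)+2d_Y(x,y_0)\bigr)^2\lesssim\Phi(y_0).
$$
Hence
\begin{equation}\label{close}
d_Y(y_1,y_0)^2\lesssim\Phi(y_0).
\end{equation}

Next let $b'=2\lfloor b/2\rfloor$. We claim that $\Var(g_2x_0)\lesssim\sigma_{b'}(x_0)^2$. If $b$ is
even, this follows from (ii) and \eqref{dominated}. If $b$ is odd, write $g_2=sg$ with
$g\in W_{b'}$. By (ii) and \eqref{count}, the law of $g$ is at most a constant multiple of the
uniform law on $W_{b'}$. The claim follows from
$\Var(g_2x_0)=\Var(gx_0)\leq\Ex\,d_Y(x_0,gx_0)^2$.
Since $b'-k\in\{0,2,4,6\}$, we conclude from \eqref{triangle} and \eqref{control} that
$$
\Var(g_2x_0)\lesssim\bigl(\sigma_k(y_0)+\sigma_{b'-k}(y_0)+2d_Y(x_0,y_0)\bigr)^2\lesssim\Phi(y_0).
$$

\smallskip
{\it Step 2: upper bound for the long side.}
By (ii), we have $\Ex\,d_Y(x_0,g_3y_0)^2\leq(1+\eta)\Phi(y_0)$ and
$\Ex\,d_Y(x,g_1z)^2\geq(1-\eta)E_{\omega_k*\omega_t}(x,z)$. By (i) and (iii), Proposition
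\ref{opposite} applies. Together with Step 1 and $\eta\leq\eps\leq1/4$, it gives
\begin{equation}\label{upper}
E_{\omega_k*\omega_t}(x,z)\leq(1+K_2\eps)\,\Phi(y_0)
\end{equation}
for a constant $K_2$ depending only on $m$.

\smallskip
{\it Step 3: lower bound for the long side.}
Proposition \ref{growth} gives
$$
E_{\omega_k*\omega_t}(x,z)\geq E_{\omega_k}(x,y_1)+E_{\omega_t}(y_1,z)
\geq\Phi(y_1)+E_{\omega_t}(y_1,z).
$$
The integer $k$ is a sum of $\lceil k/t\rceil\leq\ell/t$ even integers, each at most $t$. So by
\eqref{dominated}, \eqref{triangle} and Lemma \ref{comparison} with $n=t$,
$$
\Phi(y_1)\leq mq^2\sigma_k(y_1)^2\leq mq^2K_1(\ell/t)^2E_{\omega_t}(y_1,z).
$$
Therefore, with $\kappa=(t/\ell)^2/(mq^2K_1)$,
\begin{equation}\label{lower}
E_{\omega_k*\omega_t}(x,z)\geq(1+\kappa)\,\Phi(y_1).
\end{equation}

\smallskip
{\it Step 4: the fixed point.}
Choose $c_0\leq 1$ so that $2mq^2K_1K_2c_0\leq1$. Then $K_2\eps\leq\kappa/2$, and \eqref{upper} and
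\eqref{lower} give
$$
\Phi(y_1)\leq\frac{1+\kappa/2}{1+\kappa}\,\Phi(y_0).
$$
Repeating the construction, we obtain points $y_0,y_1,y_2,\dots$ along which $\Phi$ decays
geometrically. By \eqref{close} they converge to a point $y_\infty$, and by \eqref{control} we have
$\sigma_2(y_\infty)=0$. Thus $F^+$ fixes $y_\infty$, and $F$ fixes the midpoint of $y_\infty$ and
$sy_\infty$.
\end{proof}

\section{The Pythagorean defect and the invariant $\delta$}

It remains to show that the defect is small for the spaces of interest. We give three estimates.
The hypothesis of the second is of the kind used by Toyoda \cite{Toyoda} to bound $\delta$.

\begin{Proposition}\label{cones}
Let $Y$ be a $\cat$ space.
\begin{enumerate}
\item If every tangent cone of $Y$ embeds isometrically in a Hilbert space, then
$\eps_Y(\lambda)\leq\lambda$.
\item If every space of directions of $Y$ is covered by $L$ balls of radius $\theta$, then
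$\eps_Y(\lambda)\leq4\theta+L\lambda$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\cor(U,V)\leq\lambda$. Put $o=\bary V$, $u=\pi_o(U)$ and $v=\pi_o(V)$, and let
$P=(\Ex|u|^2\,\Ex|v|^2)^{1/2}$. By \eqref{cosine}, inequality \eqref{pyth} will follow from
$\Ex\langle u,v\rangle\leq\eps P$. Let $v'$ be a copy of $v$ independent of $u$. By Lemma
\ref{firstvar}, we have $\Ex\langle u,v'\rangle\leq0$. So it suffices to bound
$\Ex\langle u,v\rangle-\Ex\langle u,v'\rangle$.

In case (1), embed the cone so that its vertex goes to the origin. Inner products are then
preserved, and \eqref{cor} bounds the difference by $\lambda P$.

In case (2), let $e_1,\dots,e_L$ be the centers of the balls. To each nonzero $a\in TC_oY$ assign an
index $i(a)$ such that the direction of $a$ is within $\theta$ of $e_{i(a)}$. Let
$\varphi(a)\in\R^L$ be $|a|$ times the $i(a)$-th basis vector, and let $\varphi$ vanish at the
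vertex. The matrix $T=(\cos\angle(e_i,e_j))$ has operator norm at most $L$, and
$$
|\langle a,a'\rangle-\langle\varphi(a),T\varphi(a')\rangle|\leq2\theta|a||a'| .
$$
Applying \eqref{cor} to $\varphi(u)$ and $T\varphi(v)$, we bound the difference by
$(4\theta+L\lambda)P$.
\end{proof}

\begin{Example}\label{examples}
Condition (1) holds for every Hadamard manifold, that is, for every complete simply connected
Riemannian manifold of nonpositive sectional curvature, possibly modelled on a Hilbert space. It
also holds for the Weil--Petersson completion of Teichm\"uller space. This is a $\cat$ space, each
of whose tangent cones is the product of a Euclidean orthant and a Euclidean space
\cite{Wolpert1, Wolpert2}.

For a piecewise Euclidean $\cat$ complex with finitely many shapes and bounded valence, condition
(2) holds for every $\theta>0$ with some finite $L$. An example is the Euclidean building of
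$\mathrm{PGL}(n,\Q_p)$.
\end{Example}

\begin{Example}\label{L2}
Let $Y$ be a separable $\cat$ space and $\Omega$ a probability space. In the $\cat$ space
$L^2(\Omega;Y)$, barycenters are taken pointwise. Integrating \eqref{pyth} over $\Omega$, we get
$\eps_{L^2(\Omega;Y)}\leq\eps_Y$.
\end{Example}

The third estimate uses the invariant of Izeki and Nayatani \cite{IN}.

\begin{Definition}
Let $\nu$ be a finitely supported probability measure on $Y$, not a Dirac measure, with barycenter
$\overline\nu$. Let $\delta(\nu)$ be the infimum of
$\Vert\int\iota\,d\nu\Vert^2/\int\Vert\iota\Vert^2d\nu$ over the $1$-Lipschitz maps $\iota$ from
the support of $\nu$ to a Hilbert space which satisfy $\Vert\iota(p)\Vert=d_Y(\overline\nu,p)$. Put
$\delta(Y)=\sup_\nu\delta(\nu)$.
\end{Definition}

It is shown in \cite{IN} that $\delta(Y)\leq\sup_p\delta(TC_pY)$.

\begin{Proposition}\label{delta}
For every $\cat$ space $Y$, we have $\eps_Y(\lambda)\leq\sqrt{\delta(Y)+\lambda}$.
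\end{Proposition}

\begin{proof}
Write $\delta=\delta(Y)$. We may assume that $0<\delta+\lambda<1$. Let $\cor(U,V)\leq\lambda$. We
first show that
\begin{equation}\label{poincare}
\Ex\,d_Y(U,V)^2\geq(1-\delta-\lambda)\Var V .
\end{equation}
Let $\nu$ be the average of the laws of $U$ and $V$; if it is a Dirac measure there is nothing to
prove. Let $\iota$ be as in the definition of $\delta(\nu)$. By \eqref{cor},
\begin{align*}
\Ex\,d_Y(U,V)^2&\geq\Ex\Vert\iota(U)-\iota(V)\Vert^2\\
&\geq(1-\lambda)\bigl(\Var\iota(U)+\Var\iota(V)+\tfrac12\Vert\Ex\iota(U)-\Ex\iota(V)\Vert^2\bigr)\\
&=2(1-\lambda)\Bigl(\int\Vert\iota\Vert^2d\nu-\Bigl\Vert\int\iota\,d\nu\Bigr\Vert^2\Bigr).
\end{align*}
Since $2\int\Vert\iota\Vert^2d\nu\geq\Ex\,d_Y(V,\overline\nu)^2\geq\Var V$, optimizing over $\iota$
gives \eqref{poincare}.

Now put $o=\bary V$ and $a=\sqrt{\delta+\lambda}$. Let $U_a$ be the point at parameter $a$ on the
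geodesic $[0,1]\to Y$ from $o$ to $U$. It is a function of $U$, so \eqref{poincare} applies to $U_a$
and $V$. Combining this with \eqref{cat}, we obtain
$$
(1-a^2)\Var V\leq(1-a)\Var V+a\,\Ex\,d_Y(U,V)^2-a(1-a)\,\Ex\,d_Y(U,o)^2 .
$$
After division by $a$, this is \eqref{pyth} with $\eps=a$.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{main}
For each $m\geq2$ there is a constant $c>0$ with the following property. Let $1/4<d<1$, and put
$\gamma=d-1/4$. Let $\mathcal Y$ consist of the $\cat$ spaces $Y$ which satisfy at least one of the
following conditions:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item every tangent cone of $Y$ embeds isometrically in a Hilbert space,
\item $\delta(Y)\leq c\gamma^4$,
\item every space of directions of $Y$ is covered by at most $q^{\gamma\ell/10}$ balls of radius
$c\gamma^2$,
\end{enumerate}
together with the spaces $L^2(\Omega;Y)$ for separable $Y$ of these kinds. Then a random group at
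density $d$ has property F$\mathcal Y$. In particular, it has fixed-point property for all Hadamard
manifolds.

For the spaces in {\rm (a)}, the conclusion holds for $\Gamma(m,\ell,N)$, with probability tending to
one, as soon as $N\geq K\ell^5q^{\ell/4}$, where $K$ depends only on $m$.
\end{Theorem}

\begin{proof}
We apply Theorem \ref{general} with $t=2\lfloor\gamma\ell/3\rfloor$ and $\eta=q^{-\gamma\ell/8}$. For
large $\ell$ we have $8\leq t\leq\ell/2$, $(t/\ell)^2\geq\gamma^2/4$, $\eta\leq c_0(t/\ell)^2$ and
$$
K_0\,\ell\,\eta^{-2}q^{(\ell+3t)/4}\leq K_0\,\ell\,q^{(1/4+3\gamma/4)\ell}\leq\lfloor q^{d\ell}\rfloor .
$$
By Propositions \ref{cones} and \ref{delta}, the defect $\eps_Y(3\eta)$ is at most
$$
3\eta,\qquad\sqrt{c\gamma^4+3\eta},\qquad4c\gamma^2+3q^{-\gamma\ell/40}
$$
in the cases (a), (b) and (c) respectively. If $c$ is small in terms of $c_0$, then each of these is
at most $c_0\gamma^2/4$ for large $\ell$. The spaces $L^2(\Omega;Y)$ are covered by Example \ref{L2}.
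For the last assertion, take instead $t=8$ and $3\eta=c_0(8/\ell)^2$.
\end{proof}

Ashcroft \cite{Ashcroft} proved that a random group at density $d<1/4$ does not have property (T).
Such a group acts isometrically on a Hilbert space without a fixed point. We therefore obtain

\begin{Corollary}
The threshold density for fixed-point property for the family of all Hadamard manifolds, of finite or
infinite dimension, is $1/4$.
\end{Corollary}

The passage from fixed points to (3) below is the one used by Fisher and Silberman \cite{FS}.

\begin{Corollary}\label{consequences}
A random group $\Gamma$ at density $1/4<d<1/2$ is an infinite hyperbolic group with all of the
following properties.
\begin{enumerate}
\item For every $n$, every homomorphism $\Gamma\to\mathrm{GL}(n,\C)$ is conjugate into
$\mathrm U(n)$. In particular, every homomorphism $\Gamma\to\mathrm{GL}(n,\Z)$ has finite image.
\item Every homomorphism from $\Gamma$ to the mapping class group of a closed orientable surface has
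finite image.
\item Every volume-preserving $C^1$ action of $\Gamma$ on a closed Riemannian manifold preserves a
measurable Riemannian metric.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (1), apply Theorem \ref{main} to the Hadamard manifold $\mathrm{GL}(n,\C)/\mathrm U(n)$. A
relatively compact subgroup of $\mathrm{GL}(n,\Z)$ is finite.

For (2), we may assume by (1) that the genus is at least two. By Example \ref{examples}, the image of
$\Gamma$ fixes a point of the Weil--Petersson completion. Such a point is a marked stable curve, and
its stabilizer contains with finite index the abelian group generated by the Dehn twists about the
pinched curves. So the image is virtually abelian. It also has property (T), and hence it is finite.

For (3), let $M$ be the manifold and $n$ its dimension. A measurable orthonormal frame identifies the
measurable metrics at finite $L^2$-distance from the given one with
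$L^2(M;\mathrm{GL}(n,\R)/\mathrm O(n))$. Each element of $\Gamma$ preserves volume and has bounded
derivative, so $\Gamma$ acts isometrically on this space. A fixed point is an invariant metric.
\end{proof}

\begin{Remark}
Theorem \ref{main} makes no assertion at density exactly $1/4$. The lower bound for the threshold uses
an infinite-dimensional space; for finite-dimensional Hadamard manifolds alone, our theorem and
\cite{OW, Agol, HW} place the threshold between $1/6$ and $1/4$. Condition (c) does not cover the
buildings of all the groups $\mathrm{PGL}(n,\Q_p)$ at once, so we do not claim that every linear
representation has finite image.
\end{Remark}

\section{Appendix}

We prove Proposition \ref{random}. We use the matrix Bernstein inequality in the following form
\cite[Theorem 1.6]{Tropp}. Let $X_i$ be finitely many independent real random $n_1\times n_2$ matrices
with $\Ex X_i=0$ and $\Vert X_i\Vert\leq R$. Suppose that $\Vert\sum\Ex X_iX_i^{T}\Vert$ and
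$\Vert\sum\Ex X_i^{T}X_i\Vert$ are at most $v$. Then for every $a\geq0$,
\begin{equation}\label{bernstein}
\mathbb P\Bigl(\Bigl\Vert\sum X_i\Bigr\Vert\geq a\Bigr)\leq
(n_1+n_2)\exp\Bigl(-\frac{a^2/2}{v+Ra/3}\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition \ref{random}]
Put $I_1=W_k^*W_t^*$, $I_2=W_b^*$ and $I_3=I_4=W_k^*$. The uniform measures on these sets are
$\omega_k*\omega_t$, $\omega_b$, $\omega_k$ and $\omega_k$. Each set has at most $M:=q^{k+t}$ elements.
Concatenation identifies $I_1\times I_2\times I_3\times I_4$ with a set $I$ of cyclically reduced words
of length $\ell$. By \eqref{count}, a relator lies in $I$ with probability at least $p:=q^{-15}$.

By Chernoff's inequality, the number $n$ of relators lying in $I$ is at least $pN/2$, except with
probability $e^{-pN/8}$. We condition on which relators lie in $I$, assuming $n\geq pN/2$. These
relators are then independent and uniform in $I$. Let $(g_1,g_2,g_3,g_4)$ be the four components of one
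of them, selected uniformly from the $n$. Then (i) holds.

Each element of $I_j$ is the $j$-th component of $n/|I_j|\geq n/M$ of these relators on average. By
Chernoff's inequality again, (ii) fails with probability at most $8M\exp(-\eta^2n/3M)$.

Let $j\in\{2,4\}$. For the $i$-th relator in $I$, let $Z_i$ be the $I_1\times I_j$ matrix whose only
nonzero entry is $\sqrt{|I_1||I_j|}$, placed at the pair formed by its first and $j$-th components.
Then $\Ex Z_iZ_i^{T}$ and $\Ex Z_i^{T}Z_i$ are $|I_j|$ and $|I_1|$ times the identity. Hence
\eqref{bernstein} applies to $X_i=Z_i-\Ex Z_i$ with $R=2M$ and $v=nM$. It shows that
$$
\Bigl\Vert\frac1n\sum_iZ_i-\Ex Z_1\Bigr\Vert\leq\eta,
$$
except with probability $2M\exp(-\eta^2n/4M)$. Adding up, the total probability of failure is at most
$$
e^{-pN/8}+12M\exp(-\eta^2pN/8M).
$$
Since $M\leq q^\ell$, this is at most $e^{-\ell}$ if $K_0$ is large in terms of $m$.

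It remains to deduce (iii) from these estimates. From now on the relators are fixed, and $\Ex$ refers
to the selection of one of them. Let $\varphi$ and $\psi$ be real functions on $I_1$ and $I_j$ with
$\Ex\varphi(g_1)=\Ex\psi(g_j)=0$. Denote by $\overline\varphi$, $\overline\psi$ their means, and by
$\Vert\varphi\Vert$, $\Vert\psi\Vert$ their $L^2$-norms, for the uniform probability measures. The
matrix estimate says that
$$
\Ex\,\varphi(g_1)\psi(g_j)\leq\overline\varphi\,\overline\psi+\eta\Vert\varphi\Vert\Vert\psi\Vert .
$$
By (ii), we have $|\overline\varphi|\leq\eta\Vert\varphi\Vert$ and
$(1-\eta)\Vert\varphi\Vert^2\leq\Ex\varphi(g_1)^2$, and likewise for $\psi$. Therefore
$\cor(g_1,g_j)\leq(\eta^2+\eta)/(1-\eta)\leq3\eta$.
\end{proof}

\end{document}
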